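\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Hc}{\mathcal H_\omega}
\newcommand{\Jc}{\mathcal J}
\newcommand{\AM}{{\rm AM}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}

\title{Regularity of weak critical points of the K-energy and applications to the scalar curvature equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a compact K\"ahler manifold, finite energy minimizers of the K-energy are known to be smooth. We remove the minimality assumption: every finite energy critical point whose volume form is positive almost everywhere is a smooth csck metric. The energy may be twisted by a closed form of any sign, so it need not be convex. More generally, if the first variation lies in $L^p$ and $p$ exceeds the complex dimension, then the potential is a K\"ahler potential of class $W^{4,p}$. This range is optimal. As an application, distributional solutions of the csck equation are smooth if their logarithmic volume ratio or their Laplacian is bounded. An example shows that neither a bounded volume ratio nor a Laplacian in $L^r$, $r<\infty$, is enough.
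\end{abstract}

\section{Introduction and main results}

Throughout, $(X,\omega)$ is a compact connected K\"ahler manifold of dimension $n$, and $V=\int_X\omega^n$. We write $dd^c=i\partial\bar\partial$ and $\omega_u=\omega+dd^cu$. The space of smooth K\"ahler potentials is $\Hc$, and $\Ec^1$ is its finite energy completion. We put
\[
\mu=V^{-1}\omega^n,\qquad \nu_u=V^{-1}\omega_u^n,
\]
and we write $\nu_u=e^{F_u}\mu$ when $\nu_u$ is absolutely continuous.

Fix a smooth closed real $(1,1)$-form $\chi$, with no condition on its sign. The twisted scalar curvature of a K\"ahler metric $g$ is $S_\chi(g)=S_g-\Tr^g\chi$. Its average in the class of $\omega$ is denoted by $\bar S_\chi$. The equation $S_\chi(\omega_u)=\bar S_\chi$ is the Euler--Lagrange equation of the twisted K-energy $E_\chi:\Ec^1\to(-\infty,\infty]$, recalled in Section 2. For $\chi=0$ its solutions are the constant scalar curvature K\"ahler (csck) metrics. Our starting point is a result of Berman, Darvas and Lu.

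\begin{theorem}[Theorem 1.4 in \cite{BDL2}]\label{thm:BDL}
If the class of $\omega$ contains a csck metric, then all minimizers of $E_0$ on $\Ec^1$ are smooth csck potentials.
\end{theorem}

Chen and Cheng \cite{CC1,CC2} removed the existence assumption, proving a conjecture from \cite{DR}, and they also allowed $\chi\ge0$. Recently Liu \cite{Liu} treated minimizers on polarized klt varieties. These results concern global minimizers of a convex functional. We show that a first order condition already forces regularity, whether or not $E_\chi$ is convex.

For $u,v\in\Ec^1$ let $\delta(u,v)\in[0,\infty]$ be the smallest $\delta$ such that
\[
u-\delta\le v\le u+\delta,\qquad e^{-\delta}\omega_u^n\le\omega_v^n\le e^\delta\omega_u^n.
\]
Let $1<p<\infty$, $q=p/(p-1)$ and $\Lambda\ge0$. We call $u\in\Ec^1$ \emph{$(p,\Lambda)$-critical} if $E_\chi(u)<\infty$ and
\begin{equation}\label{eq:crit}
E_\chi(v)\ge E_\chi(u)-\Lambda\|v-u\|_{L^q(\nu_u)}-o(\delta(u,v))\quad\text{as }\delta(u,v)\to0.
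\end{equation}
When $\Lambda=0$ we simply call $u$ \emph{critical}. Only variations that change both the potential and the logarithm of its volume form by a uniformly small amount are tested. Weak geodesics need not be of this kind. So even for $\chi=0$, convexity does not directly show that a critical point is a minimizer.

\begin{theorem}\label{thm:main}
Suppose $u\in\Ec^1$ is a critical point of $E_\chi$ and $e^{F_u}>0$ almost everywhere. Then $u\in\Hc$ and $S_\chi(\omega_u)=\bar S_\chi$.
\end{theorem}

For $\chi=0$ the metric $\omega_u$ is then unique up to automorphisms, by \cite{BB}. The positivity assumption is needed. Indeed, if $\omega$ is Ricci flat, then $E_0$ is the entropy, and $u$ is critical whenever $\nu_u$ is a normalized restriction of $\mu$. Theorem \ref{thm:main} is the case $\Lambda=0$ of the following characterization.

\begin{theorem}\label{thm:Lp}
Let $n<p<\infty$. Suppose $u\in\Ec^1$, $E_\chi(u)<\infty$ and $e^{F_u}>0$ almost everywhere. Then $u$ is $(p,\Lambda)$-critical if and only if
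\[
u\in W^{4,p}(X),\qquad\omega_u>0,\qquad\|S_\chi(\omega_u)-\bar S_\chi\|_{L^p(\nu_u)}\le\Lambda .
\]
\end{theorem}

In particular $\omega_u$ is a H\"older continuous K\"ahler metric. This fails for $p=n\ge2$ (Remark \ref{rem:sharp}). For minimizers, and for points of finite slope with respect to Darvas' metrics $d_q$ \cite{Da}, positivity is automatic.

\begin{corollary}\label{cor:min}
Let $u\in\Ec^1$ with $E_\chi(u)<\infty$.

\noindent(i) If $E_\chi(v)\ge E_\chi(u)$ for all $v\in\Ec^1$ uniformly close to $u$, then $u\in\Hc$ and $S_\chi(\omega_u)=\bar S_\chi$.

\noindent(ii) Let $n<p<\infty$ and $u\in\Ec^q$. If $E_\chi(v)\ge E_\chi(u)-\Lambda d_q(u,v)$ for all $v\in\Ec^q$ uniformly close to $u$, then $u\in W^{4,p}$ and $\omega_u>0$.
\end{corollary}

Part (i) contains Theorem \ref{thm:BDL} and its extension in \cite{CC2}. It also removes the sign condition from the existence theorem of \cite{CC2}.

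\begin{corollary}\label{cor:exist}
If $E_\chi$ is $J$-proper on $\Hc$, then it attains its minimum on $\Hc$. In particular $S_\chi(\omega_u)=\bar S_\chi$ has a smooth solution.
\end{corollary}

Weak solutions can also be defined by duality, as in He--Zeng \cite{HZ}. Put $\eta=\chi-\Ric\omega$. Let $u$ be a bounded $\omega$-psh function with $\nu_u=e^F\mu$, where $F:X\to\mathbb R$ is a Borel function integrable against $\omega\wedge\omega_u^{n-1}$. We say that $S_\chi(\omega_u)=s$ \emph{in the sense of distributions} if
\begin{equation}\label{eq:dist}
n\int_X(F\,dd^c\zeta+\zeta\eta)\wedge\omega_u^{n-1}=-\int_X\zeta s\,\omega_u^n,\qquad\zeta\in C^\infty(X).
\end{equation}

\begin{theorem}\label{thm:weyl}
Suppose \eqref{eq:dist} holds with $s\in L^p(\nu_u)$, $n<p<\infty$, and that either $F$ or $\Delta_\omega u$ is bounded. Then $u\in W^{4,p}$ and $\omega_u>0$. If $s$ is smooth, then $u\in\Hc$.
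\end{theorem}

One would like to assume only what is needed to make sense of \eqref{eq:dist}. Our last result shows that this is impossible.

\begin{theorem}\label{thm:counter}
Let $2<r<\infty$ and $\chi=0$. On a flat torus of complex dimension two there is an $\omega$-psh function $u\in W^{2,r}$ that satisfies \eqref{eq:dist} with $s=0$, and for which $F$ is bounded above but not essentially bounded below. In particular $\omega_u$ is not a K\"ahler metric.
\end{theorem}

\paragraph{Relation to earlier work.}
To our knowledge, the best previous result on weak solutions not assumed to be minimizers is that of \cite{HZ}, which requires $C^{-1}\omega\le\omega_u\le C\omega$. The estimates of \cite{CC1}, and their versions with scalar curvature in $L^p$ \cite{LZZ,LS}, are a priori estimates for smooth metrics. Metric slopes and resolvents of the K-energy are studied in \cite{LW,Zh}. Theorem \ref{thm:weyl} has no local analogue: B\l ocki's function $(1+|z_1|^2)|z_2|$ on $\mathbb C^2$ has constant Monge--Amp\`ere density \cite{Bl}. We do not treat singular varieties or big classes.

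Several of our tools come from elsewhere. Lemmas \ref{lem:trace} and \ref{lem:grad} adapt computations of \cite{CC1}, and the auxiliary Monge--Amp\`ere equations follow \cite{CC1,GPT}. We smooth potentials by an Aubin--Yau deformation, as in \cite{Be,DZ}. That it preserves lower bounds on the scalar curvature is analogous to the use of the Ricci flow in \cite{Ba}. The system \eqref{eq:system} is a variant of the continuity method of \cite{BDL2} and of the Ricci iteration \cite{Ru}. A fixed point method for perturbed csck equations appears in \cite{Liu}. Theorem \ref{thm:counter} uses convex integration \cite{MS} with staircase laminates \cite{Fa,KMSX}.

\section{Preliminaries}

Fix $t_0>0$ such that $\omega/2\le\omega+t\eta\le2\omega$ for $|t|\le t_0$. The letter $\theta$ denotes one of the K\"ahler forms $\omega+t\eta$, and $\theta_\phi=\theta+dd^c\phi$. Constants are uniform in $\theta$. Unless a measure is indicated, $\|\cdot\|_r$ is the norm of $L^r(\mu)$. For a measure, $\|\cdot\|$ is the total variation.

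\subsection{Monge--Amp\`ere equations}

We use the comparison and domination principles, integration by parts in $\Ec^1$, and the following facts. A general reference is \cite{GZ}.

\begin{itemize}
\item[(P1)] If $m$ is a non-pluripolar measure and $T_i$ are closed positive $(1,1)$-currents with $T_i^n\ge h_i^nm$, then $T_1\wedge\dots\wedge T_n\ge h_1\cdots h_nm$ \cite[Proposition 1.11]{BEGZ}.
\item[(P2)] A non-pluripolar measure of mass $\int_X\theta^n$ equals $\theta_\phi^n$ for some $\theta$-psh $\phi$, and $\phi$ has zero Lelong numbers. By Skoda's theorem, $e^{-\phi}\in L^r$ for all $r<\infty$ whenever $\phi$ has zero Lelong numbers.
\item[(P3)] If $\theta_\phi^n=h\mu$ has full mass and $h\in L^r$, $r>1$, then $\phi$ is continuous and $\osc\phi\le C_r\|h\|_r^{1/n}$. Convergence of densities in $L^r$ implies uniform convergence of normalized potentials. If $h$ is smooth and positive, then $\phi$ is a smooth K\"ahler potential (Ko\l odziej, Yau).
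\item[(P4)] If $m\ne0$ is a finite non-pluripolar measure and $a>0$, then $\theta_\phi^n=e^{a\phi}m$ has a unique solution of full mass. Subsolutions lie below supersolutions \cite[Section 4]{DDL}. The solution is smooth if $m$ is a smooth volume form (Aubin, Yau).
\item[(P5)] For a smooth solution of $\theta_\phi^n=e^F\mu$ and $r>2n$, the norm $\|dd^c\phi\|_{W^{1,r}}$ is bounded in terms of $\|F\|_{W^{1,r}}$ \cite{CH}.
\item[(P6)] For each $\alpha\in(0,1)$ there is $\beta<1$ such that every psh weak solution $\phi\in C^{1,\beta}$ of $\det(\phi_{i\bar j})=h$, with $0<h\in C^\alpha$, is locally $C^{2,\alpha}$ \cite{LLZ}.
\end{itemize}

The next lemma provides variations of an arbitrary finite energy potential.

\begin{lemma}\label{lem:var}
Let $u\in\Ec^1$, let $U$ be a Borel set, $r>0$ and $\eps\in\mathbb R$. There is $v\in\Ec^1$, lying between $u$ and $u+\eps$, such that $\nu_v=e^{(v-u-\eps\one_U)/r}\nu_u$.
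\end{lemma}

\begin{proof}
For large $k$, let $v_k$ solve the equation with $\nu_u$ replaced by $\one_{\{u>-k\}}\nu_u$. By (P4), $v_k$ decreases to some $v\ge u+\min(\eps,0)$. On each plurifine open set $\{u>-m\}$ the $v_k$ are uniformly bounded, so the equation passes to the limit there, and hence on $X$. On $W=\{v>u+\max(\eps,0)\}$ we have $d\nu_v/d\nu_u>1$, while $\nu_v(W)\le\nu_u(W)$ by the comparison principle. Thus $\nu_u(W)=0$, and $W$ is empty by the domination principle.
\end{proof}

\subsection{The energy functionals}

For $u,v\in\Ec^1$ put $\Sigma=\sum_{j=0}^{n-1}\omega_v^j\wedge\omega_u^{n-1-j}$ and $c=nV^{-1}\int_X\eta\wedge\omega^{n-1}=-\bar S_\chi$. The functionals $\AM$ and $\Jc_\eta$ vanish at $0$ and satisfy
\begin{align*}
\AM(v)-\AM(u)&=\frac1{(n+1)V}\sum_{j=0}^n\int_X(v-u)\,\omega_v^j\wedge\omega_u^{n-j},\\
\Jc_\eta(v)-\Jc_\eta(u)&=\frac1V\int_X(v-u)\,\eta\wedge\Sigma-c\,(\AM(v)-\AM(u)).
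\end{align*}
The twisted K-energy is
\[
E_\chi(u)=\int_XF_u\,d\nu_u+\Jc_\eta(u),
\]
with value $+\infty$ if $\nu_u$ is not absolutely continuous. It is invariant under adding constants. For any smooth K\"ahler metric $g$ we have
\[
S_\chi(g)=-\Delta_g\log(g^n/\omega^n)-\Tr^g\eta .
\]
Aubin's functional is
\[
I(u,v)=\int_X(v-u)\,d(\nu_u-\nu_v)=\frac1V\int_Xd(v-u)\wedge d^c(v-u)\wedge\Sigma.
\]
If $\theta=\omega+t\eta$ and $\phi$ is bounded and $\theta$-psh, integration by parts gives
\begin{multline}\label{eq:id}
\int_X(\phi-u)\,d(\nu_v-\nu_u)+t\,(\Jc_\eta(v)-\Jc_\eta(u))\\
=\frac1V\int_X(v-u)(\theta_\phi-\omega_u)\wedge\Sigma-tc\,(\AM(v)-\AM(u)).
\end{multline}

Suppose that $E_\chi(u)<\infty$ and $\delta=\delta(u,v)\le1$, and write $\nu_v=e^\xi\nu_u$. By (P1), the probability measure $V^{-1}\omega_v^j\wedge\omega_u^{n-j}$ dominates $e^{j\xi/n}\nu_u$, whose mass is $1-O(\delta^2)$. Hence
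\begin{equation}\label{eq:TV}
\|V^{-1}\omega_v^j\wedge\omega_u^{n-j}-e^{j\xi/n}\nu_u\|=O(\delta^2).
\end{equation}
Since $\int_X\xi e^\xi d\nu_u=O(\delta^2)$, we also have
\begin{equation}\label{eq:expand}
E_\chi(v)-E_\chi(u)=\int_XF_u\,d(\nu_v-\nu_u)+\Jc_\eta(v)-\Jc_\eta(u)+O(\delta^2).
\end{equation}

\subsection{Weak geodesics}

The facts below hold in any K\"ahler class. Let $v,w\in\Hc$, and let $(u_\tau)_{0\le\tau\le1}$ be the weak geodesic from $v$ to $w$. It is $C^1$, convex in $\tau$, and
\begin{equation}\label{eq:geo}
\dot u_0\le w-v\le\dot u_1,\qquad|\dot u_\tau|\le\|w-v\|_\infty,\qquad\int_X\dot u_0\,d\nu_v=\int_X\dot u_1\,d\nu_w.
\end{equation}
If $\chi'$ is K\"ahler, then $E_{\chi'}$ is convex along the geodesic and lies above its tangents at the two ends (\cite[Theorem 1.1, Lemma 3.5]{BB}, \cite[Lemma 3.3]{BDL2}). Therefore
\begin{equation}\label{eq:mono}
\int_X\dot u_1S_{\chi'}(\omega_w)\,d\nu_w\le\int_X\dot u_0S_{\chi'}(\omega_v)\,d\nu_v .
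\end{equation}
The functional $\Jc_{\omega_v}$ is also convex along the geodesic, and $\Jc_{\omega_v}(w)-\Jc_{\omega_v}(v)\ge I(v,w)/(n+1)$ \cite[Lemma 2.1]{BDL2}. Taking the derivative at $\tau=1$ gives
\begin{equation}\label{eq:IJ}
\int_X\dot u_1(\Tr^{\omega_w}\omega_v-n)\,d\nu_w\ge\frac{I(v,w)}{n+1}.
\end{equation}

\section{Smoothing critical potentials}

\paragraph{Outline of the proof of Theorem \ref{thm:Lp}.}
Formally, the K\"ahler--Ricci flow twisted by $\chi$ moves $u$ to $u+tF_u$ in the class of $\omega+t\eta$. Proposition \ref{prop:comp} shows that $u+tF_u$ satisfies a comparison principle when $u$ is critical. This gives a bound on $F_u$ (Proposition \ref{prop:bdd}). It also shows that the Aubin--Yau deformations of $u$ have scalar curvature bounded below by an $L^{p'}$-bounded sequence, $p'<p$, and equal to it up to an error that tends to zero in $L^1$ (Proposition \ref{prop:smooth}).

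The lower bound yields $W^{2,r}$ estimates, but the error is too rough for higher estimates. We remove it by solving a system that depends on a large parameter $A$. Its solutions are regular at scale $A^{-1/2}$, and they are close to $u$ at a smaller scale because $p>n$. It follows that $F_u$ is H\"older continuous (Proposition \ref{prop:holder}).

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:Lp}]
Let $u$ be $(p,\Lambda)$-critical with $e^{F_u}>0$ almost everywhere. By Propositions \ref{prop:bdd}, \ref{prop:smooth} and \ref{prop:holder} below, $F_u$ is H\"older continuous and $u\in W^{2,r}$ for all $r<\infty$. By (P6), $u\in C^{2,\alpha}$, and so $\omega_u>0$.

We may now apply \eqref{eq:crit} to $v=u\pm\eps\zeta$ with $\zeta$ smooth. This gives
\[
\Big|\int_X\big(F_u\Delta_{\omega_u}\zeta+\zeta(\Tr^{\omega_u}\eta-c)\big)d\nu_u\Big|\le\Lambda\|\zeta\|_{L^q(\nu_u)}.
\]
Hence \eqref{eq:dist} holds for some $s$ with $\|s-\bar S_\chi\|_{L^p(\nu_u)}\le\Lambda$. The operator $\Delta_{\omega_u}$ has H\"older coefficients, so there is $F'\in W^{2,p}$ with $\Delta_{\omega_u}F'=-\Tr^{\omega_u}\eta-s$. The function $F_u-F'$ is orthogonal to $\Delta_{\omega_u}C^{2,\alpha}$, which consists of all $C^\alpha$ functions of mean zero. It is therefore constant.

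Thus $F_u\in W^{2,p}\subset W^{1,2p}$. Difference quotients of the Monge--Amp\`ere equation and $L^p$ estimates give first $u\in W^{3,2p}$ and then $u\in W^{4,p}$. If $s$ is smooth, in particular if $\Lambda=0$, Schauder estimates for the two equations give $u\in C^\infty$. The converse implication in Theorem \ref{thm:Lp} follows from Proposition \ref{prop:dist} and H\"older's inequality.
\end{proof}

In the next three propositions $u$ is $(p,\Lambda)$-critical with $p>n$. We write $\nu=\nu_u$ and $F=F_u$, and normalize $\sup_Xu=0$.

\begin{proposition}\label{prop:comp}
Let $0<|t|\le t_0$ and $\theta=\omega+t\eta$. Let $\phi$ be $\theta$-psh with $\theta_\phi^n\ge\varrho^n\omega_u^n$, $\varrho\ge0$. For $m\in\mathbb R$ the set $U=\{\phi-u-tF>m\}$ satisfies
\begin{equation}\label{eq:comp}
\int_U(n\varrho-n-tc)\,d\nu\le|t|\Lambda\min\{\nu(U),1-\nu(U)\}^{1/q}.
\end{equation}
\end{proposition}

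\begin{proof}
Replacing $\phi$ by $\max(\phi,-k)$ and $\varrho$ by $\varrho\one_{\{\phi>-k\}}$, and letting $k\to\infty$, we may assume that $\phi$ is bounded. Then $H=\phi-u-tF$ lies in $L^1(\nu)$. Approximating $m$ from above, we may also assume that $\nu(H=m)=0$.

Fix $r>0$. For small $\eps$ with $\eps t<0$, let $v$ be given by Lemma \ref{lem:var}. Then $\delta(u,v)=O(|\eps|)$, and $\zeta=(v-u)/\eps$ takes values in $[0,1]$. Combine \eqref{eq:id} with \eqref{eq:expand} and divide by $\eps$. By (P1), $V^{-1}\theta_\phi\wedge\Sigma\ge n e^{-\delta(u,v)}\varrho\nu$, and the other measures are controlled by \eqref{eq:TV}. We obtain
\[
\frac1\eps\int_XH\,d(\nu_v-\nu)+\frac t\eps\big(E_\chi(v)-E_\chi(u)\big)\ge\int_X\zeta(n\varrho-n-tc)\,d\nu-o(1)
\]
as $\eps\to0$. The first term equals
\[
\frac1r\int_X(H-m)(\zeta-\one_U)\,d\nu+o(1)=-\frac1r\int_X|H-m|\,|\zeta-\one_U|\,d\nu+o(1).
\]
For the second term apply \eqref{eq:crit} to $v-a\eps$, where $a\in\{0,1\}$. This gives
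\[
\frac1r\int_X|H-m|\,|\zeta-\one_U|\,d\nu+\int_X\zeta(n\varrho-n-tc)\,d\nu\le|t|\Lambda\|\zeta-a\|_{L^q(\nu)}+o(1).
\]
Let $r\to0$, choosing $\eps=\eps(r)$ so that the error is at most $r$. The first term stays bounded, so $\zeta\to\one_U$ in $\nu$-measure. Dropping that term and passing to the limit gives \eqref{eq:comp}.
\end{proof}

\begin{proposition}\label{prop:bdd}
The potential $u$ is continuous, and $F\in L^\infty(\nu)$.
\end{proposition}

\begin{proof}
Take $t=\pm t_0$, and fix $\gamma>0$ with $p(1/n-\gamma)>1$. Put $\Phi_0=0$ and define inductively
\[
U_i=\{\Phi_i-u-tF>m\},\qquad a_i=\nu(U_i),\qquad\Phi_{i+1}=\Phi_i+a_i^\gamma\phi_i.
\]
Here $\phi_i$ is $\theta$-psh, $\sup\phi_i=0$, and $\theta_{\phi_i}^n=(\int_X\theta^n)\,a_i^{-1}\one_{U_i}\nu$. We stop if $a_i=0$. Choose $m$ so large that $a_0$ is small.

Suppose $a_j\le2^{-j}a_0$ for $j\le i$. Then $\sum_{j\le i}a_j^\gamma\le1$, so $\theta+dd^c\Phi_{i+1}\ge a_i^\gamma\theta_{\phi_i}$. We can therefore apply \eqref{eq:comp} to $\Phi_{i+1}$ with $\varrho=\frac12a_i^{\gamma-1/n}\one_{U_i}$. Since $U_{i+1}\subset U_i$ and $\varrho$ is large on $U_i$, we get $a_{i+1}a_i^{\gamma-1/n}\le Ca_{i+1}^{1/q}$. Hence
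\[
a_{i+1}\le Ca_i^{p(1/n-\gamma)}\le a_i/2,
\]
and the induction continues. The limit $\Phi=\sum_ia_i^\gamma\phi_i$ is $\theta$-psh and satisfies
\begin{equation}\label{eq:Fbound}
-tF\le m+u-\Phi\le m-\Phi\qquad\nu\text{-almost everywhere.}
\end{equation}
Each $\phi_i$ has zero Lelong numbers, and the tails of the series are psh with respect to arbitrarily small multiples of $\theta$. So $\Phi$ has zero Lelong numbers.

For $t=-t_0$, \eqref{eq:Fbound} and (P2) show that $e^F\in L^r$ for all $r<\infty$. Thus $u$ is continuous. For either sign of $t$ and any $r>1$, H\"older's inequality now gives $\|a_i^{-1}\one_{U_i}e^F\|_r\le C_ra_i^{1/r^2-1}$. Taking $r$ close to $1$ in (P3), we get $|\phi_i|\le Ca_i^{-\gamma/2}$. So $\Phi$ is bounded, and \eqref{eq:Fbound} bounds $F$ on both sides.
\end{proof}

\begin{proposition}\label{prop:smooth}
Assume that $F\in L^\infty(\mu)$, and let $n<p'<p$. There are $t_j\to0$, smooth K\"ahler metrics $g_j=\omega+t_j\eta+dd^cv_j$ and continuous functions $\sigma_j$ such that $v_j\to u$ uniformly and
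\begin{equation}\label{eq:seq}
|\log(g_j^n/\omega^n)|\le C,\quad S_\chi(g_j)\ge\sigma_j,\quad\|\sigma_j\|_{p'}\le C,\quad\|S_\chi(g_j)-\sigma_j\|_1\to0.
\end{equation}
\end{proposition}

\begin{proof}
By (P3) there are $u_k\in\Hc$ converging uniformly to $u$, with $F_{u_k}$ uniformly bounded and converging to $F$ almost everywhere. For small $t>0$ and $\theta=\omega+t\eta$, solve
\[
\theta_\phi^n=e^{(\phi-u)/t}\omega^n,\qquad\theta_{\phi_k}^n=e^{(\phi_k-u_k)/t}\omega^n.
\]
By (P4), $\phi_k$ is smooth and $\|\phi_k-\phi\|_\infty\le\|u_k-u\|_\infty$. Let $-B\omega\le\eta\le B\omega$. At a maximum point of $\phi_k-(1+Bt)u_k$ we have $\theta_{\phi_k}\le(1+Bt)\omega_{u_k}$. At a minimum point of $\phi_k-(1-Bt)u_k$ we have $\theta_{\phi_k}\ge(1-Bt)\omega_{u_k}$. It follows that $|\phi_k-u_k|\le Ct$, and so $|\phi-u|\le Ct$.

Write $\theta_\phi^n=\varrho^n\omega_u^n$. Then $C^{-1}\le\varrho\le C$ and $\phi-u-tF=nt\log\varrho$. So \eqref{eq:comp} applies to the superlevel sets of
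\[
h=\frac{n(\varrho-1)}t-c.
\]
For $A>0$ it gives $\nu(h>A)\le(\Lambda/A)^p$ and $\int_{\{h>A\}}h\,d\nu\le\Lambda^pA^{1-p}$. In particular $h_+$ is bounded in $L^{p'}$.

To control the negative part, put $\hat h=(\varrho^n-1)/t-c$. Comparing total masses gives $\int_X\hat h\,d\nu=O(t)$. Moreover
\begin{equation}\label{eq:quad}
|\hat h-h|\le C(\varrho-1)^2/t\le C\min\{t(1+h^2),1+|h|\}.
\end{equation}
For fixed $A$, the integral of the right side over $\{h>-A\}$ tends to $0$ with $t$. For large $A$ we have $-\hat h\ge|h|/(2n)$ on $\{h\le-A\}$. Setting $x=\int_{\{h\le-A\}}|h|\,d\nu$ and using \eqref{eq:comp} for $\{h>-A\}$, we find
\[
\frac x{2n}\le\int_{\{h>-A\}}\hat h\,d\nu+O(t)\le\Lambda\Big(\frac xA\Big)^{1/q}+o(1).
\]
Together with the bound for $h_+$ this proves
\begin{equation}\label{eq:tail}
\limsup_{t\to0}\int_{\{|h|>A\}}|h|\,d\nu\le CA^{1-p}\qquad\text{for all large }A.
\end{equation}
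By \eqref{eq:quad}, it follows that $\int_X(\varrho-1)^2d\nu=o(t)$.

Write $g=\theta_{\phi_k}$ and $g^n=\varrho_k^n\omega_{u_k}^n$. Choose $k=k(t)\to\infty$ so that $\|\varrho_k-\varrho\|_p\le t^2$. The equation for $\phi_k$ and the inequality of arithmetic and geometric means give
\[
S_\chi(g)=\frac{\Tr^g\omega_{u_k}-n}t\ \ge\ \tau:=\frac{n(\varrho_k^{-1}-1)}t .
\]
The two sides have almost the same integral. Indeed $V^{-1}\int_XS_\chi(g)g^n=-c+O(t)$, while
\[
\frac1V\int_X\tau g^n=-\frac1t\int_X(\varrho_k^n-1)\,d\nu_{u_k}+O\Big(\frac1t\int_X(\varrho_k-1)^2d\mu\Big)=-c+o(1).
\]
Hence $\|S_\chi(g)-\tau\|_1\to0$. Also $\tau_-$ is bounded in $L^{p'}$, and $\limsup_{t\to0}\|(\tau-A)_+\|_1\le CA^{1-p}$ by \eqref{eq:tail}.

Take $t=t_j\to0$ and $\sigma_j=\min(\tau,A_j)$. Here $A_j\to\infty$ so slowly that $\|(\tau-A)_+\|_1\le C'A^{1-p}$ for all powers of two $A\le A_j$ beyond a fixed one. Summing over these $A$ bounds $\|\sigma_j\|_{p'}$, and \eqref{eq:seq} follows.
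\end{proof}

\begin{proposition}\label{prop:holder}
Let $u$ be the uniform limit of a sequence $v_j$ satisfying \eqref{eq:seq} with $p'>n$. Then $u\in W^{2,r}$ for all $r<\infty$, and $F_u$ is H\"older continuous.
\end{proposition}

\begin{proof}
We drop the index $j$ and write $\theta=\omega+t_j\eta$ and $v=v_j$. In this proof the symbols $\nu_w$, $F_w$, $\Sigma$ and $I$ refer to the class of $\theta$. We also put $g_w=\theta_w$, $\Delta_w=\Delta_{g_w}$ and $T_w=\Tr^{g_w}\omega$. Constants do not depend on $j$, nor on the parameter $A$ below. Note that $\Tr^\omega g_w\le CT_w^{n-1}$ whenever $F_w$ is bounded.

\medskip\noindent\emph{Step 1: second derivatives.}
We have $\Delta_vF_v\le CT_v+|\sigma_j|$. Take a smooth $b$ with $1+|\sigma_j|\le b\le2+|\sigma_j|$, and solve $\theta_\phi^n=ab^ng_v^n$ with $\sup\phi=0$, where $a$ is the normalizing constant. Since $p'>n$, the constant $a$ is bounded below, and $\phi$ is bounded by (P3). For $\rho=\phi/2-v$, the form $\Psi=g_v+dd^c\rho=(\theta+\theta_\phi)/2$ satisfies $\Tr^{g_v}\Psi\ge C^{-1}(T_v+b)$. Lemma \ref{lem:trace} below, with $A=0$ and $f=F_v$, gives
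\begin{equation}\label{eq:Tv}
\|T_v\|_r\le C_r\qquad\text{for all }r<\infty.
\end{equation}
Thus $\Delta_\omega u\in L^r$, and so $u\in W^{2,r}$. Also $F_u$ is bounded, since $g_j^n\to\omega_u^n$ weakly.

\medskip\noindent\emph{Step 2: an auxiliary system.}
Let $A$ be large and $j\ge j(A)$. Truncate $\sigma_j$ at height $A$, smooth it, and add a small constant. This gives a smooth function $\sigma$ with
\begin{equation}\label{eq:sigma}
|\sigma|\le2A,\quad\|\sigma\|_{p'}\le C,\quad\|S_\chi(g_v)-\sigma\|_1\le CA^{1-p'},\quad\int_X(S_\chi(g_v)-\sigma)\,d\nu_v=0.
\end{equation}
For $\lambda\in[0,1]$ we consider the following system for $(w,f)$, where $D=F_w-F_v$:
\begin{equation}\label{eq:system}
F_w=f+A(w-v),\qquad\Delta_wf=-\lambda\big(\Tr^{g_w}\eta+\sigma e^{-D}\big),\qquad\int_Xf\,d\mu=0.
\end{equation}
Suppose that $(w,f)$ is a smooth solution with $\|f\|_\infty\le L$. For the moment, constants may depend on $L$. The maximum principle gives
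\begin{equation}\label{eq:C0}
A|w-v|+|F_w|\le C.
\end{equation}
Moreover $\Ric g_w=\Ric\omega-dd^cf+A(g_v-g_w)$. Lemma \ref{lem:trace} with $\rho=-w$, together with \eqref{eq:Tv}, gives $\|T_w\|_r\le C_r$. Lemma \ref{lem:grad} then gives $\||\nabla f|_{g_w}\|_r\le C_rA^{1/2}$. By the Gagliardo--Nirenberg inequality,
\[
\|\nabla(w-v)\|_{2r}^2\le C_r\|w-v\|_\infty\|\Delta_\omega(w-v)\|_r\le C_r/A.
\]
So, with the gradient measured by $\omega$,
\begin{equation}\label{eq:reg}
\|T_w\|_r\le C_r,\qquad\|\nabla F_w\|_r\le C_rA^{1/2}\qquad\text{for all }r<\infty.
\end{equation}

We claim that $\|f\|_\infty\le C_1$ once $A\ge A_0(L)$, with $C_1$ independent of $L$. The functions $f$ and $F_v$ are bounded, and $\Delta_wf$ and $\Delta_vF_v$ are bounded in $L^1$. Hence $|\nabla f|_{g_w}$ and $|\nabla F_v|_{g_v}$ are bounded in $L^2$. By Cauchy--Schwarz, $f-F_v$ is bounded in $W^{1,1}$, so it lies in a fixed compact subset of $L^1$. By \eqref{eq:C0}, the measures $\nu_w-\nu_v$ have bounded densities and tend weakly to $0$ as $A\to\infty$, uniformly in $j$ and $\lambda$. Therefore
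\[
0\le\int_XD(e^D-1)\,d\nu_v=\int_X(f-F_v)\,d(\nu_w-\nu_v)-AI(v,w)\le o(1).
\]
So the bounded function $D$ tends to $0$ in measure. Fix $1<r<p'/n$ and put $b=1+|\sigma|e^{-D}$. For $A\ge A_0(L)$, H\"older's inequality bounds $\|b^ne^{F_w}\|_r$ independently of $L$. By \eqref{eq:C0} the same is true of $\|w\|_\infty$. Lemma \ref{lem:osc} now proves the claim. From here on we fix $L=C_1+1$.

We can now solve \eqref{eq:system} for $\lambda=1$. Given $f\in C^3(X)$, let $w$ solve the first equation. Let $\mathcal Tf$ be the solution of mean zero of the second equation with $\lambda=1$. It exists by the last condition in \eqref{eq:sigma}. The Aubin--Yau and Schauder estimates show that $\mathcal T:C^3\to C^3$ is continuous and compact. The fixed points of $\lambda\mathcal T$ are the solutions of \eqref{eq:system}, and they are smooth. If such a fixed point has $\|f\|_\infty\le L$, then $\|f\|_\infty<L$ by the claim. Also $\|f\|_{C^3}<L'$ for some $L'=L'(j,A)$, by \eqref{eq:reg}, (P5) and Schauder estimates. The Leray--Schauder theorem on the set $\{\|f\|_\infty<L,\ \|f\|_{C^3}<L'\}$ gives a fixed point of $\mathcal T$.

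\medskip\noindent\emph{Step 3: the solution is close to $v$.}
For this solution,
\[
S_\chi(g_w)=\sigma e^{-D}+A(\Tr^{g_w}g_v-n).
\]
Let $(u_\tau)$ be the weak geodesic from $v$ to $w$. Put $a_0=w-v-\dot u_0$ and $a_1=\dot u_1-(w-v)$. By \eqref{eq:geo} and \eqref{eq:C0},
\[
0\le a_0,a_1\le C/A,\qquad\int_Xa_0\,d\nu_v+\int_Xa_1\,d\nu_w=I(v,w).
\]
Fix $B$ such that $\chi'=\chi+B\omega$ is K\"ahler. By \eqref{eq:mono} and \eqref{eq:IJ},
\begin{multline*}
\frac{A\,I(v,w)}{n+1}\le\int_X\dot u_0(S_\chi(g_v)-\sigma)\,d\nu_v-\int_X(a_0+a_1)\sigma\,d\nu_v\\
+B\Big(\int_X\dot u_1T_w\,d\nu_w-\int_X\dot u_0T_v\,d\nu_v\Big).
\end{multline*}
The first term is at most $CA^{-p'}$. Since $\int_X(w-v)\,\omega\wedge(g_w^{n-1}-g_v^{n-1})\le0$, the last bracket is at most $\int_Xa_1T_w\,d\nu_w+\int_Xa_0T_v\,d\nu_v$. The function $Z=|\sigma|+T_v+T_w$ is bounded in $L^{p'}$. Splitting $X$ according to whether $Z\le\eps A$, we get
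\[
A\,I(v,w)\le CA^{-p'}+C\int_X(a_0+a_1)Z\,d\mu\le C\eps A\,I(v,w)+C_\eps A^{-p'}.
\]
Thus $I(v,w)\le CA^{-1-p'}$. The coefficients of $\Sigma$ are bounded in every $L^r$. So for smooth $\zeta$ and any $a>2$, integration by parts and Cauchy--Schwarz give
\begin{equation}\label{eq:close}
\Big|\int_X\zeta\,d(\nu_w-\nu_v)\Big|\le CI(v,w)^{1/2}\Big(\int_Xd\zeta\wedge d^c\zeta\wedge\Sigma\Big)^{1/2}\le C_aA^{-(1+p')/2}\|\nabla\zeta\|_a .
\end{equation}

\medskip\noindent\emph{Step 4: interpolation.}
Fix $A$ and let $j\to\infty$. By \eqref{eq:reg} and Morrey's inequality, a subsequence of $e^{F_w}$ converges uniformly to a function $h_A$ with $\|h_A\|_{C^{1-\eps}}\le C_\eps A^{1/2}$ for all $\eps\in(0,1)$. The estimate \eqref{eq:close} passes to the measure $(h_A-e^{F_u})\mu$.

Given $x\in X$ and a small $\ell>0$, take $\zeta\ge0$ supported in $B(x,\ell)$ with $\int_X\zeta\,d\mu=1$ and $|\nabla\zeta|\le C\ell^{-2n-1}$. For $a$ close to $2$ we have $\|\nabla\zeta\|_a\le C\ell^{-n-1-\eps}$. Therefore
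\[
|h_A(x)-h_{2A}(x)|\le C_\eps\big(A^{1/2}\ell^{1-\eps}+A^{-(1+p')/2}\ell^{-n-1-\eps}\big).
\]
Since $p'>n$, we can take $\ell=A^{-\kappa}$ with $\frac12<\kappa<\frac{1+p'}{2(1+n)}$. For small $\eps$ the right side is at most $CA^{-\gamma}$, with $\gamma>0$. Summing over powers of two, and identifying the limit by \eqref{eq:close}, we get $\|h_A-e^{F_u}\|_\infty\le CA^{-\gamma}$. As $\|h_A\|_{C^{1/2}}\le CA^{1/2}$, the function $e^{F_u}$ is H\"older continuous.
\end{proof}

It remains to prove the three estimates used above. In them $g$ is a smooth K\"ahler metric on $X$ and $T=\Tr^g\omega$. Norms, gradients and $\Delta$ refer to $g$, and integrals are taken against $g^n$. Constants depend only on $C_0$, $r$, $\omega$ and $\eta$.

\begin{lemma}\label{lem:trace}
Suppose $\Ric g=\Ric\omega-dd^cf+A(g'-g)$, where $A\ge0$ and $g'$ is K\"ahler. Put $T'=\Tr^{g'}\omega$. Let $\rho$ be a smooth function with $\Psi=g+dd^c\rho\ge0$, and assume that
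\[
|f|+|\rho|\le C_0,\qquad T+(\Delta f)_+\le C_0(\Tr^g\Psi+1+A).
\]
Let $r\ge1$. If $A=0$, then $\int T^r\le C\int1$. If $A\ge1$, then $\int T^r\le C\int(T')^r$.
\end{lemma}

\begin{proof}
The form $P=\omega/T$ has trace one, so $Q=g-P$ satisfies $0\le Q\le g$. Also $\langle g',P\rangle\ge|\omega|^2/(TT')\ge T/(nT')$. The Chern--Lu inequality $\Delta\log T\ge\langle\Ric g,P\rangle-CT$ therefore gives
\[
\Delta\log T\ge-\Delta f+\langle dd^cf,Q\rangle-CT+A\Big(\frac T{nT'}-1\Big).
\]
Put $k=f-\beta\rho$ and $H=\log T-rk$. Since $\Psi\ge0$, we have $\langle dd^cf,Q\rangle\ge\langle dd^ck,Q\rangle-n\beta$. Also $-r\Delta k=-r\Delta f+r\beta(\Tr^g\Psi-n)$. For a large constant $\beta$ we obtain
\begin{equation}\label{eq:H}
\Delta H\ge\langle dd^ck,Q\rangle+T+\frac{AT}{nT'}-C(1+A).
\end{equation}
If $n=1$ then $Q=0$. If $n\ge2$ then $T\langle dd^ck,Q\rangle g^n=n(n-1)\,dd^ck\wedge\omega\wedge g^{n-2}$. Integrate by parts and use $\nabla\log T=\nabla H+r\nabla k$:
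\[
\int e^{rH}\langle dd^ck,Q\rangle=\int e^{rH}\,{\rm Re}\,Q\big((1-r)\nabla H+r\nabla k,\nabla k\big)\ge-r\int e^{rH}|\nabla H|^2=\int e^{rH}\Delta H.
\]
Multiply \eqref{eq:H} by $e^{rH}$, which is comparable to $T^r$, and integrate. This gives
\[
\int T^{r+1}+A\int T^{r+1}/T'\le C(1+A)\int T^r .
\]
Both conclusions follow from H\"older's inequality.
\end{proof}

\begin{lemma}\label{lem:grad}
Let $A\ge1$ and $\lambda\in[0,1]$. Suppose $\Ric g\ge\Ric\omega-dd^cf-Ag$ and $\Delta f=-\lambda\Tr^g\eta-b$, where $|f|\le C_0$ and $|b|\le C_0A$. Then $\int|\nabla f|^{2r}\le C\int(T+A)^r$ for $r\ge3$.
\end{lemma}

\begin{proof}
In a unitary frame, Bochner's formula gives
\begin{multline*}
e^{-f/2}\Delta(e^{f/2}|\nabla f|^2)=\sum_{i,j}\big|f_{ij}+\tfrac12f_if_j\big|^2+|dd^cf|^2+(\Ric g+dd^cf)(\nabla f,\bar\nabla f)\\
+\tfrac12|\nabla f|^2\Delta f+2{\rm Re}\langle\nabla\Delta f,\nabla f\rangle .
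\end{multline*}
Let $\Gamma$ be the difference of the connections of $g$ and $\omega$, and put $N=g^{i\bar j}g^{k\bar l}\omega_{a\bar b}\Gamma^a_{ik}\overline{\Gamma^b_{jl}}$. The Chern--Lu formula and direct differentiation give
\[
\Delta T\ge N-T|dd^cf|-C(T+A)T,\qquad|\nabla\Tr^g\eta|\le C(T^{3/2}+T^{1/2}N^{1/2}).
\]
By Cauchy--Schwarz, the function $W=e^{f/2}|\nabla f|^2+T+A$ satisfies
\[
\Delta W\ge-C(T+A)W-2e^{f/2}{\rm Re}\langle\nabla b,\nabla f\rangle .
\]
Multiply by $W^{r-2}$ and integrate by parts, moving the derivative off $b$ as well. Since $|b|\le C_0A\le C_0W$ and $|\Delta f|\le C(T+A)$, we obtain
\[
\int W^{r-3}|\nabla W|^2\le C\int(T+A)W^{r-1}.
\]
Next, multiply the identity $e^f|\nabla f|^2=\Delta e^f-e^f\Delta f$ by $W^{r-1}$ and integrate:
\[
\int W^{r-1}|\nabla f|^2\le C\int W^{r-3}|\nabla W|^2+C\int(T+A)W^{r-1}.
\]
Hence $\int W^r\le C\int(T+A)W^{r-1}$, and H\"older's inequality concludes.
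\end{proof}

\begin{lemma}\label{lem:osc}
Let $g=\theta_w$ with $|w|\le C_0$. Let $b\ge1$ be continuous with $\|b^ng^n/\omega^n\|_r\le C_0$ for some $r>1$. If $|\Delta f|\le C_0(T+b)$, then $\osc f\le C$.
\end{lemma}

\begin{proof}
Let $m$ be a median of $f$ with respect to $g^n$. The set $K=\{f\ge m+1\}$ carries at most half of the mass. So for a small uniform $\eps>0$ there is a smooth function $h$ with
\[
0<h\le3+b^n,\qquad\int h=\int1,\qquad h\ge\tfrac32+\eps b^n\ \text{ on }K.
\]
Solve $\theta_\phi^n=hg^n$ with $\sup\phi=0$. By (P3), $|\phi|\le C$. On $K$ we have $\Tr^g\theta_\phi\ge nh^{1/n}\ge n+C^{-1}b$. For a small uniform $a>0$, the bounded function $\rho=(1-a)\phi-w$ therefore satisfies $\Delta\rho\ge C^{-1}(T+b)$ on $K$. For a large uniform $\beta$, the function $f+\beta\rho$ has no maximum point in $K$. Thus $f\le m+C$. The same argument applies to $-f$.
\end{proof}

\section{Minimizers and distributional solutions as critical points}

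We first treat the two corollaries. The only new point is the positivity of the density.

\begin{proof}[Proof of Corollary \ref{cor:min}]
In case (i), $u$ is critical, and we fix any $p\in(n,\infty)$. In case (ii) we use the estimate
\[
d_q(u,v)\le C\big(\|u-v\|_{L^q(\nu_u)}+\|u-v\|_{L^q(\nu_v)}\big)
\]
from \cite[Theorem 3]{Da}, which shows that $u$ is $(p,C\Lambda)$-critical. In both cases Proposition \ref{prop:bdd} shows that $u$ is continuous and that $F_u$ is essentially bounded outside $N=\{e^{F_u}=0\}$. It suffices to prove that $\mu(N)=0$.

For small $\eps>0$ solve $\nu_v=e^{v-u}(\nu_u+\eps\mu)$. The function $u$ is a supersolution, and $(1-\eps^{1/n})u-C\eps^{1/n}$ is a subsolution. So $0\le u-v\le C\eps^{1/n}$ and $\nu_v\le\nu_u+\eps\mu$. Comparing total masses gives
\[
\|\nu_v-\nu_u\|\le2\eps,\qquad\int_X(u-v)\,d(\nu_u+\nu_v)\le C\eps.
\]
The integrals $\int_X(u-v)\,\omega_v^j\wedge\omega_u^{n-j}$ increase with $j$, so all of them are $O(\eps)$. By \eqref{eq:id} with $t=0$, every bounded $\omega$-psh function $\phi$ satisfies
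\begin{equation}\label{eq:dual}
\int_X(u-v)\,\omega_\phi\wedge\Sigma\le C(1+\|\phi\|_\infty)\eps .
\end{equation}
Taking $\phi=0$ gives $|\Jc_\eta(v)-\Jc_\eta(u)|\le C\eps$.

Let $\zeta\ge0$ with $\|\zeta\|_{L^p(\nu_u)}\le1$. Since $p>n$, (P3) provides a uniformly bounded $\phi$ with $\nu_\phi\ge\zeta^n\nu_u$. Then \eqref{eq:dual} and (P1) give $\int_X(u-v)\zeta\,d\nu_u\le C\eps$. Thus $\|u-v\|_{L^q(\nu_u)}\le C\eps$, and $d_q(u,v)\le C(\eps+\eps^{1/n+1/q})\le C\eps$.

On $N$ the density of $\nu_v$ lies in $[\eps/2,\eps]$. Outside $N$, both densities lie in a fixed compact subset of $(0,\infty)$. Hence
\[
E_\chi(v)-E_\chi(u)\le\tfrac12\mu(N)\,\eps\log\eps+C\eps.
\]
By hypothesis the left side is at least $-C\eps$. Letting $\eps\to0$ gives $\mu(N)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exist}]
The functional $\Jc_\eta$ is bounded where $J$ is bounded. So a minimizing sequence in $\Hc$ has bounded $J$ and bounded entropy. After normalization, a subsequence converges in $d_1$ \cite[Theorem 2.17]{BBEGZ}. By \cite{BDL1}, the entropy is $d_1$-lower semicontinuous, $\Jc_\eta$ is $d_1$-continuous, and each potential in $\Ec^1$ is a $d_1$-limit of smooth ones with convergent entropy. The limit therefore minimizes $E_\chi$ on $\Ec^1$, and Corollary \ref{cor:min} applies.
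\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weyl}]
By the next proposition, $u$ is $(p,\Lambda)$-critical for some $\Lambda$. Its density $e^F$ is positive. The conclusions now follow from the first part of the proof of Theorem \ref{thm:Lp}.
\end{proof}

\begin{proposition}\label{prop:dist}
Suppose \eqref{eq:dist} holds with $s\in L^1(\nu_u)$, and that $F$ or $\Delta_\omega u$ is bounded. Then, as $\delta=\delta(u,v)\to0$,
\[
E_\chi(v)-E_\chi(u)\ge-\int_X(v-u)(s-\bar S_\chi)\,d\nu_u-O(\delta^2).
\]
\end{proposition}

\begin{proof}
In both cases $F$ is bounded above, so $u$ and $v$ are continuous. Choose a constant $C$ with $G=F-C\le0$. We may replace $F$ by $G$ in \eqref{eq:dist}. Write $\nu_v=e^\xi\nu_u$ and $\varphi=v-u$.

There are smooth $u_k$ converging uniformly to $u$ with $\int_XG\,\omega_{u_k}\wedge\omega_u^{n-1}\to\int_XG\,\omega_u^n$. If $\Delta_\omega u$ is bounded, this follows by mollification and dominated convergence. If $F$ is bounded, take $u_k\in\Hc$ with $F_{u_k}\to F$ boundedly almost everywhere. By (P1) and the equality of total masses, $\omega_{u_k}\wedge\omega_u^{n-1}$ then tends to $\omega_u^n$ in total variation.

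Take also $v_k\in\Hc$ converging uniformly to $v$, with densities converging boundedly almost everywhere. Since $G\le0$, (P1) gives
\[
\limsup_k\frac1V\int_XG\,\omega_{v_k}\wedge\omega_u^{n-1}\le\int_XGe^{\xi/n}d\nu_u .
\]
Testing \eqref{eq:dist} with $v_k-u_k$, we obtain
\[
\int_XF\,d(\nu_v-\nu_u)+O(\delta^2)=n\int_XG(e^{\xi/n}-1)\,d\nu_u\ge-\frac nV\int_X\varphi\,\eta\wedge\omega_u^{n-1}-\int_X\varphi s\,d\nu_u .
\]
By \eqref{eq:TV} we have $\AM(v)-\AM(u)=\int_X\varphi\,d\nu_u+O(\delta^2)$. In view of \eqref{eq:expand}, it remains to check that $\int_X\varphi\,\eta\wedge(\Sigma-n\omega_u^{n-1})=O(\delta^2)$. This integral is a sum of terms $-\int_Xd\varphi\wedge d^c\varphi\wedge\eta\wedge\Theta$ with $\Theta=\omega_v^j\wedge\omega_u^{n-2-j}$. Each term is bounded by a multiple of
\[
\int_Xd\varphi\wedge d^c\varphi\wedge\omega\wedge\Theta=-\int_X\varphi\,dd^c\varphi\wedge\omega_u\wedge\Theta+\int_Xu\,(dd^c\varphi)^2\wedge\Theta .
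\]
Taking first and second differences in $j$ in \eqref{eq:TV}, we see that the two measures on the right have total variation $O(\delta)$ and $O(\delta^2)$ respectively. This completes the proof.
\end{proof}

\begin{remark}\label{rem:sharp}
Let $n\ge2$. In a coordinate ball take $u=\eps\zeta(z)|z|^2\sin\log\log(1/|z|)$, where $\zeta$ is a cut-off function at $0$ and $\eps$ is small. Then $\omega/2\le\omega_u\le2\omega$, and $|\nabla^{2+k}u|\le C|z|^{-k}/|\log|z||$ for $k=1,2$. So $\omega_u\in W^{2,n}\cap W^{1,2n}$, and \eqref{eq:dist} holds with $s\in L^n$. By Proposition \ref{prop:dist}, $u$ is $(n,\Lambda)$-critical for some $\Lambda$. But $\omega_u$ is discontinuous at $0$.
\end{remark}

\section{A singular distributional solution}

To prove Theorem \ref{thm:counter} we construct a potential for which the current $F\omega_u$ is closed. We work with pairs $P=(M,N)$ of real symmetric $2\times2$ matrices. Put
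\[
\mathcal U=\{M>0,\ N>0,\ \det M<1\},\qquad\mathcal K=\{P\in\mathcal U\mid N=-(\log\det M)M\},
\]
and $\gamma(P)=1+(\tr M)^r+\tr N$. A \emph{splitting} of $P$ is a convex combination $P=mP'+(1-m)P''$, with $P',P''\in\mathcal U$ and $P'-P''=(a\,e\otimes e,b\,e\otimes e)$ for some $e\in\mathbb R^2$ and $a,b\in\mathbb R$. The segment $[P',P'']$ lies in $\mathcal U$, since $\det M$ is affine on it. Finitely many successive splittings produce a \emph{laminate} of $P$, consisting of points $P_i$ with weights $m_i$.

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Let $\Gamma$ and $P_0=(M_0,N_0)$ be given by Lemma \ref{lem:lam} below. We construct smooth maps $\Phi_k:\mathbb R^2/\mathbb Z^2\to\mathbb R^2$ of mean zero and increasing compact sets $Z_k$, starting from $\Phi_0=0$ and $Z_0=\emptyset$. For $k\ge1$ we require that $Q_k=P_0+D^2\Phi_k$ takes values in $\mathcal U$, and that
\begin{equation}\label{eq:iter}
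Q_{k+1}=Q_k\in\mathcal K\text{ on }Z_k,\qquad\int_{Z_k^c}\Gamma(Q_k)<2^{-k},\qquad\int_{Z_k^c}\gamma(Q_{k+1})<2^{-k}.
\end{equation}

A splitting can be realized on any open set where $Q_k$ equals the constant $P$. Add to $\Phi_k$ the map $(a,b)\,l^{-2}h(l\,e\cdot x)\,\zeta(x)$, where $\zeta$ is a cut-off function and $l$ is large. Here $h$ is smooth and periodic, and $h''\in[-m,1-m]$ takes the two extreme values outside a set of small measure. The new Hessian pair equals $P'$ and $P''$ on open sets that fill almost the proportions $m$ and $1-m$. The remaining set has arbitrarily small measure, and there the pair stays in a fixed compact subset of $\mathcal U$. Repeating this realizes any laminate in the same sense.

To pass from $k$ to $k+1$, fill most of $Z_k^c$ with finitely many small disjoint balls. On slightly smaller balls, replace $\Phi_k$ by its second order Taylor polynomial at the centre. With a cut-off, this changes $Q_k$ arbitrarily little. Then realize the laminates of Lemma \ref{lem:lam} in these balls, and add to $Z_k$ most of the set where the new pair lies in $\mathcal K$. Since $\Gamma$ is locally bounded and upper semicontinuous, \eqref{eq:iter} holds when the balls and all the errors are small enough.

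By \eqref{eq:iter}, the two components of $\Phi_k$ converge in $W^{2,r}$ and $W^{2,1}$ respectively. The limit $(M,N)=P_0+D^2\Phi$ lies in $\mathcal K$ almost everywhere. By the choice of $P_0$, the first step makes $\det M$ take two different values on sets of positive measure.

On $X=\mathbb C^2/(\mathbb Z^2+i\mathbb Z^2)$ let $\omega=\frac i4\sum(M_0)_{jk}dz_j\wedge d\bar z_k$. Let $u$ be the first component of $\Phi({\rm Re}\,z)$. Then $\omega_u$ has matrix $M/4$, and $F=\log(\det M/\det M_0)$ is bounded above. The matrix of $F\omega_u$ is $-(N+M\log\det M_0)/4$. It is integrable, and it is a constant matrix plus a Hessian. So $F\omega_u$ is closed, and \eqref{eq:dist} holds with $s=0$. If $F$ were essentially bounded, Theorem \ref{thm:weyl} would make it smooth and harmonic, hence constant. This is not the case.
\end{proof}

\begin{lemma}\label{lem:lam}
There is a locally bounded upper semicontinuous function $\Gamma\ge\gamma$ on $\mathcal U$ such that, for every $\eps>0$, each $P\in\mathcal U$ has a laminate with
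\[
\sum_im_i\gamma(P_i)\le\Gamma(P),\qquad\sum_{P_i\notin\mathcal K}m_i\Gamma(P_i)\le\eps.
\]
For some $P_0$, these laminates contain two points of $\mathcal K$ with different values of $\det M$.
\end{lemma}

\begin{proof}
Diagonalize $M$ and $N$ simultaneously: $M=M_1+M_2$ and $N=z_1M_1+z_2M_2$, where $M_i\ge0$ has rank one and $z_1\ge z_2>0$. Put $d=\det M$ and $y=z_1-z_2$. Rescaling $M_1$ and changing $z_1$ is a splitting direction, along which $(d,dz_1)$ are affine coordinates. The same holds for the index $2$. This gives two moves when $y>0$. In each move $P$ splits into a point of $\mathcal K$ and a remainder of weight $m$, with $md'y'=dy$.

\emph{Move 1.} Let $d'<d<e^{-z_2}$. Keep $M_2$ and $z_2$, and split off the point of $\mathcal K$ with determinant $e^{-z_2}$. The remainder has determinant $d'$ and weight $m=(e^{-z_2}-d)/(e^{-z_2}-d')$.

\emph{Move 2.} Let $e^{-z_1}<d<d'<1$. Keep $M_1$ and $z_1$, and split off the point of $\mathcal K$ with determinant $e^{-z_1}$. The remainder has determinant $d'$ and weight $m=(d-e^{-z_1})/(d'-e^{-z_1})\le d/d'$. Here $z_2$ decreases by at most $y/(de^{z_1}-1)$, and the move is allowed if $z_2$ stays positive.

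Fix $\kappa\in(0,1/10)$ with $(1-3\kappa)^{1-r}\le2(1-\kappa)$, and consider the open set
\[
\mathcal G=\{y>10,\quad z_2>1/y,\quad de^{z_2}<1-\kappa,\quad de^{z_2-1/y}>1-2\kappa\}.
\]
For $P\in\mathcal G$ put $\alpha=2-e^{-z_2}/d\in(1-3\kappa,1-\kappa)$. Apply Move 1 from $d$ to $\alpha d$. It has $m=1/2$ and $y'=2y/\alpha$. Then apply Move 2 from $\alpha d$ back to $d$. This lowers $z_2$ by at most $y'/(e^{y'}/2-1)\le1/(2y)$, and it does not lower $y'$. So the remainder $P^*$ lies in $\mathcal G$ again. Its weight is $m^*\le\alpha/2$, and
\[
M^*=\alpha M_1+\alpha^{-1}M_2,\qquad z_1^*\le2z_1/\alpha,\qquad z_2^*\le z_2 .
\]
It follows that $m^*\gamma(P^*)\le(1-\kappa)\gamma(P)$. The two points split off have different determinants. They contribute at most $C\gamma(P)$ to $\sum m_i\gamma(P_i)$, because their first matrices are at most $2M$ and $\tr N$ is linear and positive. Repeating this cycle $l$ times gives laminates with $\sum m_i\gamma(P_i)\le C_1\gamma(P)$, whose single remainder contributes at most $(1-\kappa)^l\gamma(P)$.

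Next consider the open set $\mathcal G'=\{y>0,\ d<e^{-z_2}\}$. For $P\in\mathcal G'$ apply Move 1 with a very small $d'$, so that $y'\ge dy/d'$. Then apply Move 2 up to the determinant $(1-3\kappa/2)e^{-z_2}$. As $d'\to0$ the decrease in $z_2$ tends to zero, so the remainder lies in $\mathcal G$. The choices can be made locally uniformly in $P$.

Finally, let $P\in\mathcal U$ be arbitrary. Keep $M_1$ and $z_1$, and split $(d,dz_2)$ into two points. The first has a fixed determinant in $(d,1)$ and a very small $z_2$. The second has a very small determinant, and therefore a very large $z_2$. Both lie in $\mathcal G'$, the second after exchanging the indices. Since $\mathcal G'$ is open, a translate of this splitting works for all pairs near $P$.

Let $\Gamma_0(P)$ be the supremum of $\sum m_i\gamma(P_i)$ over the laminates so constructed, where for $P\in\mathcal G$ only the cycles are used. It is locally bounded, and $\Gamma_0\le C_1\gamma$ on $\mathcal G$. Its upper semicontinuous regularization $\Gamma$ has the same properties, and $\Gamma\ge\gamma$ by convexity of $\gamma$. All remainders lie in $\mathcal G$, so the required inequalities hold for large $l$. Any $P_0\in\mathcal G$ has the last property.
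\end{proof}

\end{document}
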